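\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{exam}[subsection]{Example}
\newtheorem*{prob}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\begin{document}
\baselineskip=17pt

\title[Closed ideals and linear systems]{Closed ideals and linear systems\\ in the $\cC^\infty$ class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, in any number of variables, the matrices of smooth functions whose columns generate a closed module, and in particular the closed finitely generated ideals of $\cC^\infty(\Omega)$. This answers the problem of division of distributions for systems with smooth coefficients. The criterion is an inequality of {\L}ojasiewicz type for jets at a bounded number of points. The gluing step of the proof also leads to a solution of Whitney's extension problem in the $\cC^\infty$ class: the existence of a smooth extension from an arbitrary subset of $\R^n$ is decided by $\omega^n+2$ refinements of Glaeser type, and no finite number suffices in the plane.
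\end{abstract}

\maketitle

\section{Introduction}

Consider, on an open set $\Omega\subset\R^n$, a linear system
\begin{equation}\label{system}
Ag=f,
\end{equation}
where $A$ is a $q\times p$ matrix with entries in $\cC^\infty(\Omega)$. The right-hand sides for which there is a smooth solution form the submodule $\cM=A\,\cC^\infty(\Omega)^p$ of the Fr\'echet space $\cC^\infty(\Omega)^q$. For $q=1$, this is an arbitrary finitely generated ideal. By a \emph{formal solution at $x$} we mean a solution in formal power series of the system obtained from \eqref{system} by Taylor expansion at $x$. Whitney's spectral theorem and duality give the following classical result; see \cite[Chapters II and VII]{Mal}.

\begin{thm}\label{classical}
Each of these statements implies the other two:
\begin{enumerate}[(i)]
\item The module $\cM$ is closed.
\item For smooth $f$, the system \eqref{system} has a smooth solution as soon as it has a formal solution at every point.
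\item The system ${}^t\!A\,T=S$ has a distribution solution for every $S\in\mathcal{D}'(\Omega)^p$ such that ${}^tg\,S=0$ for all smooth $g$ with $Ag=0$.
\end{enumerate}
\end{thm}

The \emph{division problem}, which originates with Schwartz, asks for which $A$ these properties hold. They hold for a polynomial (H\"ormander \cite{Ho}), for a real-analytic function ({\L}ojasiewicz \cite{Lo}), for a real-analytic matrix (Malgrange \cite{Mal}) and for a function in a quasianalytic Denjoy-Carleman class (Bierstone and Milman \cite{BM3}). Other sufficient conditions are given in \cite{Tou}. In the opposite direction, if $q=1$ and $\cM$ is closed, with zero set $Z$, then a {\L}ojasiewicz inequality
\begin{equation}\label{loj}
|A(x)|\geq c\dist(x,Z)^\nu
\end{equation}
holds on each compact set. This is also sufficient when $n=1$ (see \cite{Ro,El}, and \cite{BFJ} for tempered distributions), but not when $n\geq2$ \cite[Section V.4]{Tou}. We know of no published characterization in several variables; the closed range problem for multiplication operators is recorded as open in \cite{AM}.

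Theorem \ref{main} below gives such a characterization for all $n$, $p$ and $q$. Inequality \eqref{loj} compares $x$ with one other point, a nearest zero. We replace it by an inequality between two seminorms on a finite-dimensional space, which compares $x$ with a bounded number of points. We also show that $\cM$ is closed if and only if formal solutions, when they exist everywhere, can always be chosen with locally bounded jets of any given order. No compatibility between the choices at different points is required.

The method comes from Thilliez's study of {\L}ojasiewicz ideals in Denjoy-Carleman classes \cite{Th}. There, the open mapping theorem turns a divisibility property into an estimate, which is tested on cutoff functions at a variable scale in order to bound the derivatives of $1/\varphi$, for a generator $\varphi$. A system has no such distinguished quotient. We therefore apply the cutoffs to approximate relations and approximate solutions, at scales given by the singular values of $A$ acting on jets. The number of points is controlled by the finiteness theorem of Fefferman \cite{F1} and Fefferman--Luli \cite{FL}.

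The converse requires a criterion for gluing formal solutions into a smooth one, and this criterion applies to a second question. Whitney's extension problem asks how to recognize the restrictions of $\cC^m$ functions to a set $E\subset\R^n$. For finite $m$, it was solved by Fefferman \cite{F2}, after work of Glaeser \cite{Gl} and Bierstone, Milman and Paw{\l}ucki \cite{BMP}. The case $m=\infty$ reduces to that of finite $m$ for $n=1$ \cite{Me} and for semicoherent subanalytic sets \cite{BM2}, but Paw{\l}ucki \cite{Pa} showed that it does not in general. Theorem \ref{whitney} settles the case $m=\infty$ for arbitrary sets, for which we know of no earlier criterion. The last section recovers Malgrange's theorem, for quasianalytic matrices as well, and gives examples concerning the number of points and of refinements.

\section{Jets and bundles}

\subsection{Notation}
Functions are real-valued; a complex system can be viewed as a real one of twice the size. We put $\cF=\R[[X_1,\ldots,X_n]]$ and identify the ring $\cP_m=\cF/(X)^{m+1}$ with the space of polynomials of degree at most $m$. Truncation at order $m$ is denoted by $\pi_m$, and $\cP_m^d$ carries the euclidean norm $|\cdot|$ of the coefficients. By Krull's theorem, a coset of a submodule of $\cF^d$ is determined by its truncations. We write $T_xf$ for the Taylor series of $f$ at $x$ and $T^m_xf$ for its $m$-jet. The supremum on $K$ of the derivatives of $f$ of order at most $m$ is $\|f\|_{K,m}$, and $\|f\|_m=\|f\|_{\R^n,m}$.

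A \emph{field} of order $m$ on a finite set $Y$ is a family $P=(P_y)_{y\in Y}$ of elements of $\cP^d_m$. With $\tilde P_y(t)=P_y(t-y)$, its Whitney norm is
\[
W_m(P)=\max_{y\in Y}|P_y|+\max_{y\neq z,\ |J|\leq m}\frac{|\partial^J(\tilde P_y-\tilde P_z)(y)|}{|y-z|^{m+1-|J|}}.
\]
Taylor's formula and Whitney's extension theorem \cite{W1} give
\begin{equation}\label{ext}
W_m(P)\asymp\inf\{\|f\|_{m+1}: f\in\cC^\infty(\R^n)^d,\ T^m_yf=P_y\text{ for } y\in Y\},
\end{equation}
with constants depending only on $m$, $n$ and $d$.

\subsection{Basic tools}
We use Whitney's spectral theorem in both finite and infinite order, with $T_x^\infty=T_x$.

\begin{thm}[{\cite{W2}, \cite[Chapter II]{Mal}}]\label{spectral}
Let $m\leq\infty$ and let $S$ be a $\cC^\infty(\Omega)$-submodule of $\cC^m(\Omega)^d$. The closure of $S$ consists of all $f$ such that $T^m_xf\in T^m_xS$ for every $x\in\Omega$.
\end{thm}

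The next result is the $\cC^{m,1}$ finiteness theorem for vector-valued jets.

\begin{thm}[\cite{F1,FL}]\label{finite}
There are an integer $k_m$ and a constant $C$, depending only on $m$, $n$ and $d$, with the following property. Let $E\subset\R^n$, let $M>0$, and for each $x\in E$ let $V_x$ be a coset of a $\cP_m$-submodule of $\cP^d_m$. Assume that every $Y\subset E$ with at most $k_m$ points carries a field $P$ with $P_y\in V_y$ and $W_m(P)\leq M$. Then there is $g\in\cC^m(\R^n)^d$ with $\|g\|_m\leq CM$ and $T^m_xg\in V_x$ for all $x\in E$.
\end{thm}

Given $r>0$, fix a smooth function $\chi$ supported in $B(0,r)$ and equal to $1$ near $\overline B(0,r/2)$, and put $\chi_{x,\delta}(t)=\chi((t-x)/\delta)$.

\begin{lem}\label{cutoff}
Let $N\leq D+1$. There is a constant $C$ such that, for $0<\delta\leq1$ and $u$ smooth near $\overline B(x,r)$,
\[
\|\chi_{x,\delta}u\|_N\leq C\delta^{-N}\bigl(|T^D_xu|+\delta^{D+1}\|u\|_{\overline B(x,r),D+1}\bigr).
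\]
\end{lem}

\begin{proof}
On $B(x,r\delta)$, Taylor's formula bounds $|\partial^Ju|$, for $|J|\leq N$, by $C\delta^{-|J|}$ times the expression in parentheses. Now apply the Leibniz formula.
\end{proof}

\subsection{Bundles}\label{bundles}
A \emph{bundle} on $\Omega$ is a family $H=(H_x)_{x\in\Omega}$ in which each \emph{fibre} $H_x$ is either empty or a coset of a submodule of $\cF^d$. A \emph{section} of $H$ is a function $g\in\cC^\infty(\Omega)^d$ with $T_xg\in H_x$ for all $x$.

We use the following variant, for formal series, of the Glaeser refinement of \cite{Gl,BMP,F2}. The \emph{refinement} $H'$ has as fibre $H'_x$ the set of those $G\in H_x$ with this property: for every $m$ there are a neighborhood $U$ of $x$ and a constant $M$ such that every set $Y\subset U$ containing $x$, with at most $k_m+1$ points, carries a field $P$ satisfying
\[
P_x=\pi_mG,\qquad P_y\in\pi_mH_y\ \ (y\in Y),\qquad W_m(P)\leq M.
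\]
By \eqref{ext}, multiplication by the jets of a fixed test function is bounded for $W_m$, uniformly in $Y$. Hence $G_1+F(G_2-G_3)\in H'_x$ whenever $G_1,G_2,G_3\in H'_x$ and $F\in\cF$, so that $H'$ is a bundle. Refinement is a local operation, it preserves inclusions, and $H'$ has the same sections as $H$.

Let $G\in H'_x$ and $m\geq0$. We apply Theorem \ref{finite} on $U$, with $V_x=\{\pi_mG\}$ and $V_y=\pi_mH_y$ for $y\ne x$. This gives a function $g$ of class $\cC^m$ such that
\begin{equation}\label{local}
T^m_xg=\pi_mG\quad\text{and}\quad T^m_yg\in\pi_mH_y\ \text{ for all $y$ near $x$}.
\end{equation}

\begin{prop}\label{stable}
A bundle $H$ with no empty fibre and with $H'=H$ has a section.
\end{prop}

\begin{proof}
Let $S_m$ be the set of all $g\in\cC^m(\Omega)^d$ with $T^m_xg\in\pi_mH_x$ for every $x$. It is closed in $\cC^m(\Omega)^d$ and contains $S_{m+1}$. Since the fibres are cosets of submodules, the functions in \eqref{local} can be patched by partitions of unity. Thus $S_m$ is non-empty and $T^m_xS_m=\pi_mH_x$ for all $x$.

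Take $g\in S_{m+1}$. The $\cC^\infty(\Omega)$-modules $S_{m+1}-g$ and $S_m-g$ have the same $m$-jets at each point, namely $\pi_mH_x-T^m_xg$. By Theorem \ref{spectral}, $S_{m+1}$ is dense in $S_m$. We can therefore use the Mittag-Leffler procedure. Let $(K_m)$ be a compact exhaustion of $\Omega$, and choose successively $g_m\in S_m$ with $\|g_{m+1}-g_m\|_{K_m,m}\leq2^{-m}$. The limit of $(g_m)$ belongs to every $S_m$. It is smooth, and it is a section by Krull's theorem.
\end{proof}

\section{Closed modules}

Multiplication by $T_xA$ induces linear maps $A^m_x:\cP^p_m\to\cP^q_m$. Let
\[
R^m_x=\{\pi_mG: G\in\cF^p,\ (T_xA)G=0\}
\]
be the space of $m$-jets of formal relations at $x$. By Theorem \ref{spectral}, $f$ belongs to $\overline\cM$ if and only if \eqref{system} has a formal solution at every point. For such an $f$, we put
\[
\rho_m(x,f)=\min\{|\pi_mG|: G\in\cF^p,\ (T_xA)G=T_xf\}.
\]
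This is a seminorm in $f$, and it equals $\dist(\pi_mG,R^m_x)$ for any formal solution $G$ at $x$.

\begin{defin}\label{def}
The matrix $A$ satisfies the \emph{multipoint {\L}ojasiewicz condition} if to each compact set $K\subset\Omega$ and each $m\geq0$ correspond an integer $N\geq m$ and a constant $C$ with the following property. Every $x\in K$ belongs to a set $Y\subset\Omega$ of at most $N$ points such that
\begin{equation}\label{multi}
\dist(\pi_mG_x,R^m_x)\leq C\,W_N\bigl((A^N_yG_y)_{y\in Y}\bigr)
\end{equation}
for all families $(G_y)_{y\in Y}$ of elements of $\cP^p_N$.
\end{defin}

\begin{rem}
By the Artin--Rees lemma, $R^m_x=\pi_m\ker A^l_x$ for $l$ large, depending on $x$. Taking $G_y=0$ for $y\neq x$, we see that \eqref{multi} forces this equality for $l=N$. Once it holds, \eqref{multi} is a semialgebraic condition on $C$, the points of $Y$, and the $N$-jets of $A$ at these points. For $q=1$ and $m=0$, one recovers \eqref{loj} by taking for $G_y$ the jets of a solution of $Ag=\chi_{x,\delta}$, where $\delta$ is a small multiple of $\dist(x,Z)$.
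\end{rem}

\begin{thm}\label{main}
For a matrix $A$ with entries in $\cC^\infty(\Omega)$ and $\cM=A\,\cC^\infty(\Omega)^p$, these three statements are equivalent:
\begin{enumerate}
\item[$(A)$] The matrix satisfies the multipoint {\L}ojasiewicz condition.
\item[$(B)$] For every $f\in\overline\cM$ and every $m$, the function $\rho_m(\cdot,f)$ is locally bounded in $\Omega$.
\item[$(C)$] The module $\cM$ is closed.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with $(C)\Rightarrow(A)$. Fix $K$ and $m$, and choose the radius $r$ of the cutoff function so that $K+\overline B(0,r)\subset\Omega$. The map $g\mapsto Ag$ is a surjection between the Fr\'echet spaces $\cC^\infty(\Omega)^p$ and $\cM$, hence it is open. Using this twice, we find integers $s\geq l\geq m$ and a compact set $L$ with $K\subset L\subset\Omega$ such that
\begin{equation}\label{open}
\rho_m(x,h)\leq C\|h\|_{L,l}\quad\text{and}\quad\rho_l(x,h)\leq C\|h\|_{L,s}
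\end{equation}
for $x\in K$ and $h\in\cM$. Define $D\geq s$ by
\[
D+1=(l+1)(s+1).
\]
Fix $x\in K$. The constants below do not depend on $x$ or on the scale $\delta\in(0,1]$.

\emph{Step 1: approximate relations.} Let $G\in\cP^p_l$ with $|G|=1$, and put $\sigma=|A^l_xG|$. The function $h=\chi_{x,\delta}\,A\,G(\cdot-x)$ belongs to $\cM$ and admits $G$ as a formal solution at $x$. By \eqref{open} and Lemma \ref{cutoff},
\[
\dist(\pi_mG,R^m_x)=\rho_m(x,h)\leq C(\delta^{-l}\sigma+\delta).
\]
If $0<\sigma\leq1$ we take $\delta=\sigma^{1/(l+1)}$, and if $\sigma=0$ we let $\delta$ tend to $0$. We obtain
\begin{equation}\label{relation}
\dist(\pi_mG,R^m_x)\leq C\sigma^{1/(l+1)},
\end{equation}
an inequality which is trivial for $\sigma>1$.

\emph{Step 2: choice of points at the scale $\delta$.} For a test function $u$ on $\Omega$ with values in $\R^q$, and a finite set $Y\subset\Omega$, put
\[
Q_Y(u)=\inf\{W_s(P): P_y\in T^s_yu+\im A^s_y\text{ for }y\in Y\}.
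\]
These seminorms increase with $Y$, and $Q_Y(u)\leq C\|u\|_{s+1}$ by \eqref{ext}. Let $Q$ be the supremum of the $Q_Y$ over all sets with at most $k_s$ points.

Consider the space $V=\{\chi_{x,\delta}\,P(\cdot-x):P\in\cP^q_D\}$, of dimension $e=\dim\cP^q_D$. Let $\Lambda$ be the set of linear forms on $V$ that are dominated by some $Q_Y$ with $\#Y\leq k_s$. It is bounded, and $Q=\sup_{\lambda\in\Lambda}|\lambda|$ on $V$ by the Hahn--Banach theorem. As in Auerbach's lemma, choose in $\Lambda$ a basis of the span of $\Lambda$ whose determinant has at least half the supremum of the possible absolute values. By Cramer's rule, the coordinates of every $\lambda\in\Lambda$ in this basis are bounded by $2$. Let $Y_\delta$ be the union of sets $Y$ corresponding to the basis elements. Then
\begin{equation}\label{select}
\#Y_\delta\leq ek_s\qquad\text{and}\qquad Q\leq2e\,Q_{Y_\delta}\ \text{ on }V.
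\end{equation}

\emph{Step 3: approximate solutions.} Let $f\in\cC^\infty(\R^n)^q$ satisfy $\|f\|_{D+1}\leq1$ and $T^s_yf\in\im A^s_y$ for $y\in Y_\delta$. We claim that there is $G\in\cP^p_l$ with
\begin{equation}\label{approx}
|G|\leq C\delta^{-s-1}\qquad\text{and}\qquad|A^l_xG-T^l_xf|\leq C\delta^{D-s}.
\end{equation}
Put $u=\chi_{x,\delta}f$ and $u_0=\chi_{x,\delta}\,(T^D_xf)(\cdot-x)\in V$. Lemma \ref{cutoff} gives $\|u\|_{s+1}\leq C\delta^{-s-1}$ and $\|u-u_0\|_{s+1}\leq C\delta^{D-s}$. Since $Q_{Y_\delta}(u)=0$, it follows from \eqref{select} that
\[
Q(u)\leq Q(u-u_0)+2e\,Q_{Y_\delta}(u_0-u)\leq C\delta^{D-s}.
\]
Theorem \ref{finite} then provides $w\in\cC^s(\R^n)^q$ with $\|w\|_s\leq C\delta^{D-s}$ and
\[
T^s_y(u-w)\in\im A^s_y=T^s_y\cM\quad\text{for all }y\in\Omega.
\]
By Theorem \ref{spectral}, $u-w$ lies in the closure of $\cM$ in $\cC^s(\Omega)^q$. Hence there is $h\in\cM$ with $\|u-h\|_{L,s}\leq C\delta^{D-s}$. The second inequality in \eqref{open} yields $G$ with $A^l_xG=T^l_xh$ and $|G|\leq C\delta^{-s-1}$. As $T^l_xu=T^l_xf$, this proves \eqref{approx}.

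\emph{Step 4: choice of the scales.} Let $(E_i)$ be an orthonormal basis of $\cP^p_l$ such that the vectors $A^l_xE_i$ are pairwise orthogonal, and let $\sigma_i=|A^l_xE_i|$. For each $i$ with $0<\sigma_i\leq1$, put $\delta_i=\sigma_i^{1/(D+1)}$. Let $Y$ be the union of $\{x\}$ and the sets $Y_{\delta_i}$. It has at most
\[
N=\max(D,\ 1+ek_s\dim\cP^p_l)
\]
points. Let $(G_y)_{y\in Y}$ be a family in $\cP^p_N$. By \eqref{ext} and homogeneity, it suffices to bound the left-hand side of \eqref{multi} when there is a smooth $f$ with $\|f\|_{N+1}\leq1$ and $T^N_yf=A^N_yG_y$ for $y\in Y$.

Write $\pi_lG_x=\sum c_iE_i$, so that $T^l_xf=\sum c_iA^l_xE_i$. If $0<\sigma_i\leq1$, Step 3 applies with $\delta=\delta_i$. Writing $G=\sum b_jE_j$ in \eqref{approx}, we get $|b_i|\leq C\delta_i^{-s-1}$ and, by orthogonality, $\sigma_i|b_i-c_i|\leq C\delta_i^{D-s}$. Therefore
\[
|c_i|\leq C\delta_i^{-s-1}=C\sigma_i^{-1/(l+1)}.
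\]
The last bound also holds if $\sigma_i>1$, since $\sigma_i|c_i|\leq|T^l_xf|\leq C$. If $\sigma_i=0$, then $\pi_mE_i\in R^m_x$ by \eqref{relation}. Applying \eqref{relation} to the other $E_i$, we conclude that
\[
\dist(\pi_mG_x,R^m_x)\leq C\sum_{\sigma_i>0}|c_i|\,\sigma_i^{1/(l+1)}\leq C.
\]

Next we prove $(A)\Rightarrow(B)$. Let $f\in\overline\cM$ and let $K\subset\Omega$ be compact. After multiplication by a test function equal to $1$ near $K$, we may assume that $f$ has compact support. For $x\in K$, apply \eqref{multi} to truncations $G_y$ of formal solutions at the points of $Y$. By \eqref{ext}, this gives $\rho_m(x,f)\leq C\|f\|_{N+1}$.

It remains to prove $(B)\Rightarrow(C)$. By the Artin--Rees lemma, for fixed $x$ and $l$ the seminorm $\rho_l(x,\cdot)$ depends only on a jet of finite order at $x$. So it is continuous on the Fr\'echet space $\overline\cM$. Fix a point $x$, a radius $r$ with $\overline B(x,2r)\subset\Omega$, and put $K=\overline B(x,r/4)$. By $(B)$ and the Banach--Steinhaus theorem, for each $l$ there are $N(l)$ and $C$ such that
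\begin{equation}\label{onepoint}
\rho_l(z,h)\leq C\|h\|_{N(l)}
\end{equation}
for all $z\in K$ and all $h\in\overline\cM$ with compact support.

Let $f\in\overline\cM$, and let $H_y$ be the set of formal solutions of \eqref{system} at $y$. This is a bundle with no empty fibre, whose sections are the smooth solutions. Since $x$ is arbitrary, Proposition \ref{stable} reduces us to showing that $H'_x=H_x$.

We first transport a formal solution from one point to another. Let $y\neq z$ be points of $K$, let $G_y\in H_y$, and let $l\geq m$. Put
\[
l^+=l+N(l),\qquad M=1+|\pi_{l^+}G_y|,\qquad v=(\pi_{l^+}G_y)(\cdot-y).
\]
With $\delta=2|y-z|/r\leq1$, the function $h=\chi_{y,\delta}(f-Av)$ belongs to $\overline\cM$ and equals $f-Av$ near $z$. Since $T^{l^+}_y(f-Av)=0$, Lemma \ref{cutoff} gives $\|h\|_{N(l)}\leq CM\delta^{l+1}$, where $C$ may depend on $f$ and $l$ but not on $y$, $z$ or $G_y$. By \eqref{onepoint}, there is $G_z\in H_z$ with
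\[
|\pi_l(G_z-T_zv)|\leq CM|y-z|^{l+1}.
\]
Comparing with the jets of $v$ on $\{y,z\}$, we obtain
\begin{equation}\label{edge}
|\pi_lG_z|\leq CM\qquad\text{and}\qquad W_m(\pi_mG_y,\pi_mG_z)\leq CM.
\end{equation}

Now fix $G_x\in H_x$ and $m$, and put $k=k_m$. Define $l_k=m$ and $l_{i-1}=l_i^+$ for $1\leq i\leq k$. Let $Y\subset K$ contain $x$ and have at most $k+1$ points. Take a spanning tree of $Y$ of minimal total length, rooted at $x$. Starting from $G_x$, choose $G_z\in H_z$ at each vertex of depth $i$ by transport from its parent, with $l=l_i$. By \eqref{edge} and induction on the depth, the jets $P_y=\pi_mG_y$, and their Whitney norms on the edges, are bounded independently of $Y$.

Let $y,z$ be any two distinct points of $Y$. By minimality, each edge $\{a,b\}$ of the path joining them has length at most $|y-z|$. Hence
\[
|\partial^J(\tilde P_a-\tilde P_b)(a)|\leq C|y-z|^{m+1-|J|}\qquad(|J|\leq m).
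\]
As $|a-y|\leq k|y-z|$, Taylor's formula gives the same bounds at $y$, with another constant. Summing along the path, we see that $W_m(P)$ is bounded independently of $Y$. Thus $G_x\in H'_x$, as required.
\end{proof}

\section{The extension problem}

A function $f:E\to\R$ on an arbitrary set $E\subset\R^n$ defines a bundle $H(f)$ on $\R^n$, with fibre $\{G\in\cF:G(0)=f(x)\}$ for $x\in E$ and $\cF$ elsewhere. Its sections are the smooth extensions of $f$. In the same way, the smooth solutions of \eqref{system} are the sections of the bundle with fibres $\{G\in\cF^p:A(x)G(0)=f(x)\}$. This makes sense for any $A$ and $f$, even discontinuous ones.

For a bundle $H$, define $H^0=H$, $H^{\alpha+1}=(H^\alpha)'$, and $H^\lambda_x=\bigcap_{\alpha<\lambda}H^\alpha_x$ for limit ordinals $\lambda$. All these bundles have the same sections.

\begin{thm}\label{whitney}
There is a countable ordinal $\gamma$, depending only on $n$ and $d$, such that a bundle $H$ has a section if and only if $H^\gamma$ has no empty fibre. For $d=1$, one can take $\gamma=\omega^n+2$. In particular, $f:E\to\R$ extends to a $\cC^\infty$ function on $\R^n$ if and only if $H(f)^{\omega^n+2}$ has no empty fibre.
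\end{thm}

\begin{proof}
In view of Proposition \ref{stable}, it suffices to find $\gamma$ such that $H^{\gamma+1}_x=H^\gamma_x$ whenever $H^\gamma_x\neq\emptyset$. We adapt the stabilization lemma of \cite{Gl,BMP,F2}, with Hilbert--Samuel functions in place of dimensions.

Let $\mathcal H$ be the set of functions $m\mapsto\dim(\cP^d_m/\pi_mI)$, where $I$ ranges over the submodules of $\cF^d$, with the pointwise order. Passing to initial monomials, each of these functions comes from a $d$-tuple of monomial ideals, so $\mathcal H$ is countable. By Maclagan's theorem \cite{Mac}, there is no infinite antichain of monomial ideals. Together with noetherianity and Ramsey's theorem, this shows that every sequence of monomial ideals has a non-increasing subsequence. So every sequence in $\mathcal H$ has a non-decreasing subsequence. Two facts follow.
\begin{enumerate}[(a)]
\item There is no infinite strictly decreasing sequence in $\mathcal H$.
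\item For each $\eta\in\mathcal H$ there is $j$ such that, for $\eta'\in\mathcal H$, the inequality $\eta'\leq\eta$ on $\{0,\ldots,j\}$ implies $\eta'\leq\eta$.
\end{enumerate}
Indeed, if (b) failed, we could choose a counterexample $\eta_j$ for each $j$. The first term of a non-decreasing subsequence would then be at most $\eta$ everywhere, a contradiction.

Let $\eta^\alpha_x(m)$ be the codimension of $\pi_mH^\alpha_x$ in $\cP^d_m$. Whenever we use this notation, it is understood that $H^\alpha_x\neq\emptyset$. The element $\eta^\alpha_x$ of $\mathcal H$ is non-decreasing in $\alpha$, and $\eta^{\alpha+1}_x=\eta^\alpha_x$ implies $H^{\alpha+1}_x=H^\alpha_x$. Moreover, for $\eta\in\mathcal H$,
\begin{equation}\label{usc}
\eta^{\alpha+1}_x\leq\eta\quad\Longrightarrow\quad\eta^\alpha_y\leq\eta\ \text{ for all $y$ near $x$}.
\end{equation}
To see this, apply \eqref{local} to the elements of an affine basis of $\pi_mH^{\alpha+1}_x$. The $m$-jets of the resulting functions remain affinely independent near $x$, so $\eta^\alpha_y(m)\leq\eta(m)$ there. By (b), only finitely many $m$ need to be considered.

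Using (a), define countable ordinals recursively by
\[
\gamma(\eta)=\sup\{\gamma(\eta'):\eta'<\eta\}+2.
\]
We claim that if $\eta^{\gamma(\eta)}_x\leq\eta$, then $H^\beta_x$ is independent of $\beta\geq\gamma(\eta)$. Assume this for all $\eta'<\eta$, and write $\gamma(\eta)=\alpha+2$. By \eqref{usc}, we have $\eta^\alpha_y\leq\eta^{\alpha+1}_y\leq\eta$ for $y$ in an open neighborhood $U$ of $x$. If $\eta^\alpha_y=\eta$, then $H^{\alpha+1}_y=H^\alpha_y$. Otherwise $\eta'=\eta^\alpha_y$ satisfies $\eta'<\eta$, so $\gamma(\eta')\leq\alpha$ and $\eta^{\gamma(\eta')}_y\leq\eta'$. The induction hypothesis then gives $H^{\alpha+1}_y=H^\alpha_y$ again. Since refinement is local, $H^\beta=H^\alpha$ on $U$ for all $\beta\geq\alpha$. This proves the claim.

Put $\gamma=\sup_{\eta\in\mathcal H}\gamma(\eta)$. If $H^\gamma_x\neq\emptyset$, the claim applies to $\eta=\eta^\gamma_x$, and $H^{\gamma+1}_x=H^\gamma_x$.

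Finally, let $d=1$, and let $\eta$ come from a non-zero ideal. Then $\eta$ is the Hilbert function of the quotient of $\R[X_0,\ldots,X_n]$ by a non-zero monomial ideal whose generators do not involve $X_0$; such an ideal is saturated. By Gotzmann's regularity theorem \cite{Go}, there are unique integers $s\geq0$ and $n>a_1\geq\cdots\geq a_s\geq0$ such that
\[
\eta(m)=\sum_{i=1}^s\binom{m+a_i-i+1}{a_i}\qquad\text{for all }m\geq s.
\]
Put $o(\eta)=\omega^{a_1}+\cdots+\omega^{a_s}<\omega^n$; compare \cite{AP}. Eventual domination of these polynomials is the lexicographic order of the sequences $(a_i)$, so the map $o$ is non-decreasing. It is also finite-to-one, because $o(\eta)$ determines $\eta(m)$ for $m\geq s$. Write $o(\eta)=\lambda+j$, with $j$ finite and $\lambda$ zero or a limit ordinal. Only finitely many $\eta'\leq\eta$ have $o(\eta')\geq\lambda$, so induction on $\lambda$ gives $\gamma(\eta)<\lambda+\omega\leq\omega^n$. The only remaining element of $\mathcal H$ comes from the zero ideal, and it satisfies $\gamma(\eta)\leq\omega^n+2$.
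\end{proof}

\section{Further properties and examples}

\subsection{Analytic and quasianalytic matrices}
Theorem \ref{main} reduces Malgrange's theorem to a pointwise estimate. We obtain this estimate from generic standard bases, as in \cite{BM1}, and from the nearest point argument of \cite{Ho}. The hypotheses below hold for real-analytic functions, and for quasianalytic Denjoy-Carleman classes stable under derivation \cite[Section 6]{BM3}.

\begin{prop}
Let $\cQ$ be a subalgebra of $\cC^\infty(\Omega)$ containing the constants and stable under derivation. Assume that every element of $\cQ$ satisfies a {\L}ojasiewicz inequality with respect to its zero set, and that every decreasing sequence of such zero sets is stationary on each compact set. If the entries of $A$ belong to $\cQ$, then $\cM$ is closed.
\end{prop}

\begin{proof}
Fix $f\in\overline\cM$ and a closed ball $L\subset\Omega$, with interior $L^\circ$. The traces on $L$ of zero sets of elements of $\cQ$ are the closed sets of a noetherian topology. We show by noetherian induction on such a set $Z$ that every $\rho_m(\cdot,f)$ is bounded on compact subsets of $Z\cap L^\circ$. The case $Z=L$ then gives $(B)$.

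We may assume that $Z$ is irreducible. The ring $\cQ_Z$ of restrictions to $Z$ is then a domain, with fraction field $\mathbb K$, and the Taylor coefficients of $A$ define a matrix $\mathbf A$ over $\cQ_Z[[X]]$. Choose a standard basis $(\Phi_i)$ of $\mathbf A\,\mathbb K[[X]]^p$, for a monomial order compatible with the degree. After truncating and clearing denominators, we may assume that $\Phi_i=\mathbf A\Gamma_i$ with $\Gamma_i\in\cQ_Z[X]^p$. Let $\Delta\in\cQ$ represent the product of the initial coefficients of the $\Phi_i$, and let $e$ bound the degrees of their initial monomials.

Hironaka's division by the $\Phi_i$ (see \cite{BM1}) is defined over $\cQ_Z[1/\Delta]$, and commutes with evaluation at any $x\in Z$ with $\Delta(x)\neq0$. Monomial multiples of the columns of $\mathbf A$ have zero remainder. By linearity and $X$-adic continuity, so do all elements of $(T_xA)\cF^p$ after evaluation. The $m$-jets of the quotients depend only on the $(m+e)$-jet of the dividend. Hence there are $C$ and $\nu$ such that, at these points $x$,
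\begin{equation}\label{generic}
\rho_m(x,h)\leq C|\Delta(x)|^{-\nu}|T^{m+e}_xh|\qquad(h\in\overline\cM).
\end{equation}

Let $\theta\in\cQ$ define $Z$, and let $Z'$ be the zero set of $\theta^2+\Delta^2$ in $\Omega$. The induction hypothesis applies to $Z'\cap L$. Let $x$ range over a compact subset of $Z\cap L^\circ$. By \eqref{generic}, we need only consider points $x\notin Z'$ that are close to $Z'$. A nearest point $y\in Z'$ then stays in a compact subset of $L^\circ$, and $|\Delta(x)|\geq c|x-y|^\mu$ for some constants $c,\mu>0$. For any $k$, the induction hypothesis gives a formal solution $G$ at $y$ with $\pi_kG$ bounded. Applying \eqref{generic} to $h=f-A\,(\pi_kG)(\cdot-y)$, we get
\[
\rho_m(x,f)\leq C+C|x-y|^{k+1-m-e-\mu\nu},
\]
which is bounded if $k$ is large enough.
\end{proof}

\subsection{On the number of points}
The cardinality of $Y$ in Definition \ref{def} cannot be bounded in terms of $m$, $n$, $p$ and $q$ alone.

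\begin{exam}
In $\R^2$, with coordinates $(t,y)$, put $\psi(t)=\exp(-1/t^2)$ and $\varphi=\prod_{j=1}^k(y-j\psi(t))$. Multiplication by each factor is injective with closed range, so $\varphi$ generates a closed ideal. Let $f_j$ be the product of $\sqrt\psi\,\varphi/(y-j\psi)$ with a test function equal to $1$ near the origin. It is smooth, and formally divisible by $\varphi$ outside $\Gamma_j=\{y=j\psi(t),\ t\neq0\}$. At $x=(t,0)$, we have $\rho_0(x,f_j)=1/(j\sqrt{\psi(t)})$, which tends to infinity as $t\to0$. So for small $t\neq0$, inequality \eqref{multi} with $m=0$ requires $Y$ to meet each of the $k$ disjoint sets $\Gamma_j$.
\end{exam}

\subsection{On the number of refinements}
In Theorem \ref{whitney}, no finite $\gamma$ works for all functions on compact subsets of the plane. The construction iterates the phenomenon found by Paw{\l}ucki \cite{Pa}.

\begin{exam}
Fix $k\geq1$. Let $Z\subset[0,1]$ be a compact well-ordered set of order type $\omega^{k+1}+1$. Choose distinct integers $N_a\geq2$, for $a\in Z$. Choose also an unbounded family of real numbers $c_a$, with $c_a=0$ unless $a$ has Cantor--Bendixson rank $k$. With $r=1$, put
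\[
\theta_a(t)=\max(t-a,0)^{N_a}\,\chi_{a,\varepsilon_a}(t).
\]
We take the $\varepsilon_a>0$ so small that the intervals $[a,a+\varepsilon_a]$ are disjoint, and that $\theta_a$ and $c_a\theta_a^k$ have $\cC^{N_a-1}$ norm at most $2^{-N_a}$. Let $E$ be the union of the arcs
\[
E_a=\{(a+t,t^{N_a}):0\leq t\leq\varepsilon_a/2\},
\]
which is compact, and define $f(t,y)=c_ay^k$ on $E_a$.

Suppose that $f$ has a smooth extension $F$. We show by induction on $i\leq k$ that $\partial^i_yF(a,0)=k!\,c_a$ at points $a$ of rank $i$. Such a point is a limit of points of each rank $j<i$, so the functions $\partial^j_yF(\cdot,0)$, $j<i$, are flat at $a$. Thus $X_2^i$ divides $T_{(a,0)}F-c_aX_2^k$. This series is also divisible by $X_2-X_1^{N_a}$, so its order exceeds $i$, which proves the assertion. For $i=k$, it contradicts the boundedness of $\partial^k_yF$ on $E$.

Nevertheless, $H(f)^k$ has no empty fibre. For $0\leq j\leq k$, define a bundle $B^j$ by
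\[
B^j_{(a,0)}=c_aX_2^k+X_2^j(X_2-X_1^{N_a})\cF\qquad(a\in Z).
\]
At any other point, let its fibre consist of the Taylor series of the local smooth extensions of $f$. All these fibres are non-empty, and $B^0\subset H(f)$. It is therefore enough to check that $B^{j+1}\subset(B^j)'$ for $j<k$. This is clear outside $Z\times\{0\}$.

Given $a\in Z$ and $m$, put $\Theta=\sum\theta_b$ and $\Phi=\sum c_b\theta_b^k$, where the sums run over all $b\neq a$ with $N_b>m+1$. These functions are of class $\cC^{m+1}$, and their $m$-jets vanish on $Z$. For any polynomial $u$, the function
\[
g=\Phi(t)+c_a(y-\Theta(t))^k+(y-\Theta(t))^{j+1}\bigl(y-(t-a)^{N_a}\bigr)u(t,y)
\]
agrees with $f$ on $E$ near $(a,0)$. It is smooth near each point of $E\setminus(Z\times\{0\})$. At nearby points $(b,0)$ with $b\in Z\setminus\{a\}$, its $m$-jet belongs to $\pi_m(X_2^{j+1}\cF)=\pi_mB^j_{(b,0)}$. At $(a,0)$, its $m$-jet is an arbitrary element of $\pi_mB^{j+1}_{(a,0)}$ as $u$ varies. The jets of $g$ thus provide the fields required in Section \ref{bundles}.
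\end{exam}

Two questions of optimality are left open.

\begin{prob}
Is it enough to require condition $(B)$ of Theorem \ref{main} for $m=0$? For $n\geq2$, what is the least ordinal that can replace $\omega^n+2$ in Theorem \ref{whitney}?
\end{prob}

\end{document}
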